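\documentclass[envcountsame]{llncs}
\usepackage{amsmath,amssymb}
\usepackage{enumerate}

\def\reach{\leftrightarrow^*}
\def\fL{\mathsf{L}}
\def\fR{\mathsf{R}}
\def\fT{\mathsf{T}}
\def\qstart{\mathsf{start}}
\def\qstop{\mathsf{stop}}
\def\qkill{\mathsf{kill}}
\def\code#1{\langle #1\rangle}
\def\St{\mathrm{St}}
\def\GL{\mathrm{GL}}

\begin{document}

\title{Undecidability in frustration-free chains\\ and quadratic algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}
\maketitle

\begin{abstract}
We show that the spectral gap of a translation-invariant nearest-neighbour spin chain is undecidable even when the chain is frustration-free, and that frustration-freeness is itself undecidable. The second statement also says that no algorithm recognizes finite-dimensional quadratic algebras. The proof takes the simulation of Turing machines by symmetric two-letter rewriting rules, known from reconfiguration, and applies it to a machine that checks those same rules. The construction also gives an infinite finitely presented semigroup satisfying $x^2=0$, and shows that finiteness of finitely presented pro-$p$ groups is undecidable.
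\end{abstract}

\section{Introduction}
A translation-invariant spin chain is specified by one positive semidefinite matrix, which acts on every pair of neighbouring sites. The chain is \emph{frustration-free} if at every length some state is annihilated by all these terms. It is \emph{gapped} if its least positive energy stays bounded away from zero as the length grows. Cubitt, Perez-Garcia and Wolf~\cite{cpw} proved that the existence of a gap is undecidable on the square lattice, and Bausch et~al.~\cite{bclp} proved the same for chains. Both constructions use frustrated Hamiltonians.

Several results suggested that frustration-free chains might be tractable. Parent Hamiltonians of injective matrix product states are always gapped~\cite{fnw}. Finite-size criteria certify a gap from the spectrum of a finite piece~\cite{knabe,gm}. Movassagh et~al.~\cite{movassagh} studied which ranks of generic interactions force frustration. Bravyi and Gosset~\cite{bg} completely classified the gapped and the gapless frustration-free chains of qubits, leaving larger local dimensions open. In two dimensions one can encode tilings without frustration, and the gap of parent Hamiltonians is undecidable~\cite{scarpa}. On a line, however, the tiling problem only asks whether a finite digraph has a cycle. To our knowledge it has remained open whether either frustration-freeness, or the gap of a frustration-free chain, can be decided. We show that neither can.

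The first question has an algebraic form. The zero-energy states of a chain are dual to the homogeneous components of a quadratic algebra (see~\cite{pp} for background), so the chain is frustration-free exactly when the algebra is infinite-dimensional. Anick~\cite{anick} proved undecidability results for Hilbert series of finitely presented graded algebras, but we know of none for finite-dimensionality. The usual reductions for properties of presentations make the generators collapse, and homogeneous relations cannot do that. Instead, a halting computation has to destroy \emph{every} long word, including words that contain no machine head.

Our starting point is the idea with which Wrochna~\cite{wrochna} proved reconfiguration problems hard in bounded bandwidth. Symmetric rules $ab\leftrightarrow cd$ can run a Turing machine on a tape of fixed length. Applying them backwards does no harm, because a deterministic machine has only one way forward; this observation goes back to Post~\cite{post} and to Lewis and Papadimitriou~\cite{lp}. We combine it with self-simulation, a method due to G\'acs~\cite{gacs}, in the form that Durand, Romashchenko and Shen~\cite{drs} gave it for tilings of the plane. Here rewriting takes the place of the second dimension.

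\subsubsection*{Results}
From a Turing machine we compute a set of symmetric two-letter rules and a set of forbidden pairs of letters, such that every long word can be rewritten to contain a forbidden pair if and only if the machine halts (Theorem~\ref{thm:mortal}). It follows that frustration-freeness is undecidable (Theorem~\ref{thm:ff}). So is the gap of a frustration-free chain, even if the interaction is a rational projection, a known product state is a ground state, and the Hamiltonian comes from a classical reversible Markov chain (Theorem~\ref{thm:gap}). Thus the classification of~\cite{bg} has no effective extension to all local dimensions.

We then give three algebraic consequences. Finite-dimensionality of quadratic algebras is undecidable, and so is finiteness of finitely presented pro-$p$ groups. There is also an infinite finitely presented semigroup with the identity $x^2=0$. Ivanov-Pogodaev and Kanel-Belov~\cite{ipkb}, answering a question of Shevrin and Sapir, obtained one with $x^9=0$ by a long geometric construction. The exponent $2$ is optimal.

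\medskip
Each notion is defined in the section that first needs it. Only the application to groups depends on nontrivial results from the literature, and these are stated there.

\section{String rewriting systems and bounded machines}
A \emph{system} is a triple $S=(\Sigma,R,Z)$. Here $\Sigma$ is a finite alphabet, $R$ is a set of unordered pairs of words in $\Sigma^2$, called \emph{rules} and written $ab\leftrightarrow cd$, and $Z\subseteq\Sigma^2$ is a set of \emph{forbidden pairs}. Thus $(\Sigma,R)$ is a 2-balanced symmetric string rewriting system in the sense of~\cite{wrochna}. A step replaces one side of a rule, occurring as a factor (a contiguous subword), by the other side. We write $u\reach v$, and say that $v$ is \emph{reachable} from $u$, if some sequence of steps turns $u$ into $v$. This is an equivalence relation that preserves length. A one-letter rule $a\leftrightarrow b$ abbreviates the rules $ca\leftrightarrow cb$ and $ac\leftrightarrow bc$ for all $c\in\Sigma$.

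A word is \emph{legal} if it has no factor in $Z$. It is \emph{alive} if all words reachable from it are legal, and \emph{dead} otherwise. Single letters are alive, and factors of alive words are alive. The system is \emph{mortal} if it has only finitely many alive words. A system that is not mortal has alive words of every length.

We use Turing machines of the following form. A \emph{bounded machine} works on cells $0,\dots,\ell-1$, where $\ell\ge2$. Each cell has a read-only symbol from the fixed alphabet $\Theta=\{0,1,\#,\sqcup,\vdash,\dashv\}$. The markers $\vdash$ and $\dashv$ occur in the first and last cell respectively, and nowhere else. Each cell also has a writable symbol from $\Gamma=\{0,1\}\times\{0,1\}\times\Gamma_0$, whose components form the \emph{data}, \emph{guess} and \emph{work} tracks. The state set $Q$ contains distinct states $\qstart$, $\qstop$ and $\qkill$. The transition function
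\[
\delta\colon Q\times\Theta\times\Gamma\to Q\times\Gamma\times\{-1,0,+1\}
\]
never moves the head off the tape. In state $\qstop$ the head walks to the last cell without writing. The function $\delta$ is undefined exactly in state $\qkill$, and in state $\qstop$ on the last cell; these configurations are \emph{terminal}. To \emph{start} the machine means to put it in state $\qstart$ on the last cell.

We will meet configurations that no proper computation produces. Call a bounded machine \emph{total} if it reaches a terminal configuration from every configuration. A clock achieves this.

\begin{lemma}\label{lem:clock}
For every bounded machine $U_0$ there is a total bounded machine $U$ with the following property. Suppose $U_0$ terminates when started with a blank work track. Then $U$, started with the same read-only, data and guess tracks and an arbitrary work track, terminates in the same state and with the same data track as $U_0$.
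\end{lemma}
\begin{proof}
Let $Q$ and $\Gamma$ belong to $U_0$, and let $B=2|Q||\Gamma|$. A work symbol of $U$ consists of a work symbol of $U_0$, a bit marking the head of $U_0$, and a digit in base $B$. The digits form a counter.

The machine $U$ begins with a sweep to the left that blanks the work track of $U_0$, sets the counter to zero, and leaves only the last cell marked. It never returns to this phase. It then repeats rounds, keeping a state of $U_0$, initially $\qstart$, in its finite control. In a round it increments the counter, finds the leftmost marked cell, and performs one step of $U_0$ there, moving the mark. If $U_0$ has terminated, $U$ enters the same state. If the counter overflows or no cell is marked, $U$ enters $\qstop$. A round is implemented by a fixed sequence of sweeps, each of which goes in one direction and ends at an end-marker at the latest.

From any configuration, $U$ terminates or finishes its current phase or round in finitely many steps. Each later round increases the counter by one or leads to termination, so $U$ is total. A terminating run of $U_0$ repeats no configuration, so it has at most $|Q|\ell|\Gamma|^\ell<B^\ell$ of them. Hence the counter does not overflow when $U$ is started as in the statement.
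\qed\end{proof}

\section{A system that simulates itself}
In this section we prove the result from which all the others follow. Turing machines denoted by $M$ are ordinary ones, run on empty input. A \emph{square} is a word $uu$ with $u$ nonempty.

\begin{theorem}\label{thm:mortal}
From a Turing machine $M$ one can compute a system $S_M$ such that:
\begin{enumerate}[(a)]
\item if $M$ halts, then $S_M$ is mortal;
\item if $M$ does not halt, then $S_M$ has alive words of every length, and all squares are dead.
\end{enumerate}
\end{theorem}

We build a sequence of systems $S_k$, in which a block of $2^k$ letters of $S_k$ stores one letter of $S_{k+1}$. Two adjacent blocks can be locked together, and a machine then runs on them to carry out one step of $S_{k+1}$. If $M$ halts, some $S_k$ forbids everything, and mortality passes down the sequence.

\subsubsection*{The rules}
Let $V$ be any bounded machine, with states $Q$, alphabet $\Gamma$ and transition function $\delta$. Let $\code V$ and $\code M$ be binary encodings of the full transition tables. Let $k\ge2$ and $N=2^k$, with $k$ large enough to form the word
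\[
r_0r_1\dots r_{2N-1}\ =\ {\vdash}\,\code V\,\#\,\code M\,\#\,1^k\,{\sqcup}\cdots{\sqcup}\,{\dashv}\,.
\]
We define a system $S(V,M,k)$. A letter consists of an \emph{address} $i\in\mathbb Z/8N\mathbb Z$, a \emph{flag}, and a symbol of $\Gamma$. If the flag is $\circ$, the letter is \emph{free}. Otherwise the flag is one of $\fL_p,\fR_p,\fT_p$ or $q_p$ with $q\in Q$, where the \emph{position} $p\in\{0,\dots,2N-1\}$ satisfies $p\equiv i\pmod N$. The flags $\fL$ and $\fR$ mark cells to the left and right of a head, and $\fT$ marks the tip of a lock that has no head. A letter is \emph{closing} if its flag is some $\fT_p$ or its position is $2N-1$.

If $M$ halts within $k$ steps, all pairs are forbidden. Otherwise a pair $ab$ is forbidden unless it meets all of the following conditions.
\begin{enumerate}[(Z1)]
\item The address of $b$ is the address of $a$ plus one.
\item Neither letter has flag $\fR_0$, $\fL_{2N-1}$ or $\qkill_p$ for any $p$.
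\item If $a$ is free or closing, then $b$ is free or has position $0$.
\item If $a$ has position $p$ and is not closing, then $b$ has position $p+1$, and $b$ has flag $\fR_{p+1}$ exactly when $a$ does not have flag $\fL_p$.
\end{enumerate}
The rules never change addresses, so we omit addresses from the notation. In the two-letter rules below they are consecutive, and $x,x',y$ range over $\Gamma$.
\begin{enumerate}[(R1)]
\item $(\circ,x)\leftrightarrow(\circ,x')$, if $x$ and $x'$ have the same data bit.
\item $(\circ,x)\leftrightarrow(\fT_0,x)$ at addresses divisible by $N$, and\\
$(\fT_p,x)(\circ,y)\leftrightarrow(\fL_p,x)(\fT_{p+1},y)$ for $p<2N-1$.
\item $(\fT_p,x)\leftrightarrow(\qstart_p,x)$ and $(\fT_p,x)\leftrightarrow(\qstop_p,x)$, for $p=2N-1$.
\item Whenever $\delta(q,r_p,x)=(q',x',\mu)$, the rule
\[
\begin{array}{rcll}
(q_p,x)&\leftrightarrow&(q'_p,x')&\quad\text{if }\mu=0,\\
(q_p,x)(\fR_{p+1},y)&\leftrightarrow&(\fL_p,x')(q'_{p+1},y)&\quad\text{if }\mu=+1,\\
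(\fL_{p-1},y)(q_p,x)&\leftrightarrow&(q'_{p-1},y)(\fR_p,x')&\quad\text{if }\mu=-1.
\end{array}
\]
\end{enumerate}

\subsubsection*{The machine}
Let $\sigma$ be the number of letters of $S(V,M,k+1)$ and let $m=\lceil\log_2\sigma\rceil$, so that $m=O(k+\log|\code V|)$. Number these letters lexicographically. A string of $m$ bits names a letter by its value modulo $\sigma$, and every letter has a name. The \emph{data letter} of a block of $N\ge m$ cells is the letter named by its first $m$ data bits. Its \emph{guess letter} is defined in the same way from the guess bits.

Consider the following task on a tape of $2N$ cells with read-only track $r_0\dots r_{2N-1}$. Let $a,b$ be the data letters of the two halves, and let $c,d$ be their guess letters.
\begin{itemize}
\item[$(*)$] If $ab$ is forbidden in $S(V,M,k+1)$, terminate in $\qkill$. Otherwise, if $ab\leftrightarrow cd$ is a rule of $S(V,M,k+1)$, overwrite the data track with the guess track and terminate in $\qstop$. In the remaining case, terminate in $\qstop$ with the data track unchanged.
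\end{itemize}
In this task $V$, $M$ and $k$ are merely inputs, read from the tape. One has to find the middle of the tape, copy four strings of $m$ bits to the work track, run $M$ for $k+1$ steps, and check (Z1)--(Z4) and (R1)--(R4). Checking (R4) means computing one symbol of the read-only word for $k+1$ and looking up one entry of $\code V$. Apart from a bounded number of marks on the tape, all this takes space polynomial in $|\code V|+|\code M|+k$. Hence there are a single bounded machine $U_0$ and a polynomial $P$, both independent of $V,M,k$, such that $U_0$ started with a blank work track performs $(*)$ whenever
\[
2^k\ \ge\ P(|\code V|+|\code M|+k).
\]
We take $P$ large enough that this inequality also makes the read-only word fit and ensures $m\le N$.

Let $U$ be the total machine obtained from $U_0$ by Lemma~\ref{lem:clock}. Now put $V=U$. This is not circular, since $U_0$ was fixed before $V$ was chosen. Compute $k_0\ge2$ such that the inequality holds for all $k\ge k_0$, and define
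\[
S_k=S(U,M,k)\quad(k\ge k_0),\qquad S_M=S_{k_0}.
\]

\subsubsection*{The simulation}
For the next two lemmas, fix $k\ge k_0$ such that $M$ does not halt within $k$ steps. A \emph{session} is a word of $S_k$ whose sequence of flags is
\[
\fL_0\cdots\fL_{p-1}\,\fT_p\qquad\text{or}\qquad
\fL_0\cdots\fL_{p-1}\,q_p\,\fR_{p+1}\cdots\fR_{2N-1}
\]
for some $0\le p<2N$ and $q\in Q$. Sessions of the second kind are \emph{running}. They encode configurations of $U$, and (R4) relates each such configuration to its successor.

A nonempty word is \emph{complete} if it is a concatenation of free letters and sessions, its addresses are consecutive, and both its first address and its length are divisible by $N$. Such a word splits into \emph{blocks} of $N$ letters. Every session begins where a block begins, and a running session covers exactly two blocks. By inspection, each rule, in either direction, turns complete words into complete words. A complete word is legal if and only if it has no flag $\qkill_p$.

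\begin{lemma}\label{lem:trim}
Every legal word $w$ of $S_k$ with $|w|\ge4N$ has a complete factor of length greater than $|w|-4N$.
\end{lemma}
\begin{proof}
Call a letter \emph{initial} if its address is divisible by $N$ and it is free or has position $0$. Any other letter with address divisible by $N$ has position $N$. By (Z3) and (Z4), the predecessor of a letter with position $p>0$ has position $p-1$. So two letters at distance $N$ cannot both have position $N$. By (Z1), any $2N$ consecutive letters therefore include an initial one.

Take the factor that begins with the first initial letter and ends just before the last initial letter. Its length is a multiple of $N$ greater than $|w|-4N$. Its final letter is free or closing, by (Z4). Reading from the left, (Z2)--(Z4) split it into free letters and sessions.
\qed\end{proof}

Let $w$ be complete. Replace each running session by the terminal configuration that $U$ reaches from it, which exists because $U$ is total. If one of these is in state $\qkill$, we leave $\phi(w)$ undefined. Otherwise we change all flags to $\circ$ and call the result $\bar w$. We then let $\phi(w)$ be the word of $S_{k+1}$ formed by the data letters of the blocks of $\bar w$. Thus $|\phi(w)|=|w|/N$.

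\begin{lemma}\label{lem:sim}
A complete word $w$ is alive in $S_k$ if and only if $\phi(w)$ is defined and alive in $S_{k+1}$.
\end{lemma}
\begin{proof}
Suppose $w$ is alive. By (R4) we can run each running session to its terminal configuration, which cannot be in state $\qkill$. Rules (R3) and (R2) then remove all sessions. So $\phi(w)$ is defined and $w\reach\bar w$.

Let $u$ be any word of free letters reachable from $w$, and let $ab$ be a factor of $\phi(u)$. By (R1) we can give the two corresponding blocks any guess letters $c,d$. We then lock both blocks by (R2), start $U$ by (R3), and let it perform $(*)$. As $u$ is alive, $ab$ is not forbidden. If $ab\leftrightarrow cd$ is a rule of $S_{k+1}$, removing the session afterwards gives a word of free letters whose image is $\phi(u)$ with this $ab$ replaced by $cd$. By induction, every word reachable from $\phi(w)$ has the form $\phi(u)$ for such a word $u$, and is legal. So $\phi(w)$ is alive.

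For the converse, let $W$ be the set of complete words $w$ for which $\phi(w)$ is defined and alive. Words in $W$ have no flag $\qkill_p$, so they are legal. It remains to show that no step leaves $W$.

Rules (R1) and (R2) change no data bit and no running session, so they do not affect $\phi$. A rule (R4) exchanges a configuration with its successor. Since $U$ is deterministic, both lead to the same terminal configuration, so $\phi$ is unaffected in either direction. The rule (R3) with $\qstop$ exchanges a terminal configuration with a non-running session that has the same data, and again does not affect $\phi$.

Finally, let $w_1$ have a flag $\fT_{2N-1}$ where $w_2$ has $\qstart_{2N-1}$, the words being otherwise equal. Let $a,b$ be the data letters of the two blocks of this session. Whatever the work track holds, $U$ performs $(*)$ in $w_2$. If $w_1\in W$, then $ab$ is a factor of the alive word $\phi(w_1)$, so it is not forbidden and $\phi(w_2)$ is defined. If $w_2\in W$, then $\phi(w_1)$ is clearly defined. In both cases $(*)$ shows that $\phi(w_1)$ and $\phi(w_2)$ are equal or one step apart. Hence $w_1\in W$ if and only if $w_2\in W$.
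\qed\end{proof}

\begin{proof}[of Theorem~\ref{thm:mortal}]
Suppose $M$ halts, and let $k_1\ge k_0$ be least such that it halts within $k_1$ steps. Then $S_{k_1}$ has no alive word of length $2$. Let $k_0\le k<k_1$. If $S_{k+1}$ has no alive word of length $n$, then by Lemmas~\ref{lem:trim} and~\ref{lem:sim}, $S_k$ has none of length $(n+4)2^k$. By downward induction, $S_{k_0}$ is mortal.

Suppose $M$ does not halt, so that both lemmas hold for all $k\ge k_0$. Every nonempty word $v$ of $S_{k+1}$ equals $\phi(w)$ for some complete word $w$ of free letters, and $w$ is alive if $v$ is. Starting from a single letter of $S_k$, we get an alive word of $S_{k_0}$ of length $2^{k_0}2^{k_0+1}\cdots2^{k-1}$. As $k$ is arbitrary, there are alive words of every length.

It remains to treat squares. A word has \emph{period} $t\ge1$ if any two of its letters at distance $t$ are equal. Call it a \emph{near-square of period $t$} if in addition its length is at least $\max(t+1,2t-4)$. Every square is a near-square. Suppose some $S_k$ has an alive near-square $w$, and choose $k$ and $w$ so that the period $t$ is least. Let $N=2^k$. Since $|w|>t$, condition (Z1) shows that $8N$ divides $t$. So $t'=t/N$ is an integer with $8\le t'<t$.

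Let $u$ be a complete factor of $w$ given by Lemma~\ref{lem:trim}. Then $\phi(u)$ is alive, and
\[
|\phi(u)|>(2t-4-4N)/N\ge2t'-5 .
\]
So $|\phi(u)|\ge2t'-4\ge t'+1$. Two letters of $u$ at distance $t$ are both free or have the same position. In the latter case their sessions begin at distance $t$ from each other. These sessions are identical, because $u$ has period $t$ and a session ends at its first closing letter. Therefore $\bar u$ has period $t$, and $\phi(u)$ has period $t'$. This makes $\phi(u)$ an alive near-square of smaller period, a contradiction.
\qed\end{proof}

\section{Undecidability in frustration-free chains}
Let $h$ be a positive semidefinite operator on $\mathbb C^D\otimes\mathbb C^D$. For $n\ge2$, the Hamiltonian of the open chain of length $n$ is
\[
H_n=\sum_{j=1}^{n-1}h_{j,j+1},
\]
acting on $(\mathbb C^D)^{\otimes n}$, where $h_{j,j+1}$ applies $h$ to sites $j$ and $j+1$. The chain is \emph{frustration-free} if $\ker H_n\neq0$ for all $n$. The \emph{gap} $\gamma_n$ is then the least positive eigenvalue of $H_n$, and the chain is \emph{gapped} if $\inf_n\gamma_n>0$. We index the basis of $\mathbb C^D$ by an alphabet, so that a state is a complex function on words of length $n$. Passing from rewriting rules to a Hamiltonian is a familiar step, see for example~\cite{bco}.

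\begin{theorem}\label{thm:ff}
It is undecidable, given $D$ and an orthogonal projection $h$ with rational entries, whether the chain defined by $h$ is frustration-free.
\end{theorem}
\begin{proof}
Let $S_M=(\Sigma,R,Z)$. Let $h$ be the projection onto the span of the vectors $|ab\rangle-|cd\rangle$ for the rules $ab\leftrightarrow cd$ and the vectors $|ab\rangle$ for $ab\in Z$. It is rational and computable. A state lies in $\ker H_n$ exactly when every term annihilates it. This means that it takes equal values on words one step apart and vanishes on illegal words. A nonzero such function exists if and only if some word of length $n$ is alive. By Theorem~\ref{thm:mortal}, the chain is frustration-free if and only if $M$ does not halt.
\qed\end{proof}

For the gap, the chain must be frustration-free in both cases. So instead of penalizing dead words, we make them all reachable from each other. As in~\cite{cpw}, a second track carrying a gapless model supplies the low energies.

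\begin{theorem}\label{thm:gap}
From a Turing machine $M$ one can compute $D$ and a rational orthogonal projection $h$ such that the uniform product state $\Omega_n=(D^{-1/2}\sum_a|a\rangle)^{\otimes n}$ lies in $\ker H_n$ for every $n$, and:
\begin{enumerate}[(a)]
\item if $M$ halts, the chain is gapped and $\Omega_n$ is its unique ground state for all large~$n$;
\item if $M$ does not halt, $H_n$ has the eigenvalues $1-\cos(\pi l/n)$ for all $0\le l<n$.
\end{enumerate}
In case (b) the spectrum becomes dense in $[0,2]$ and $\gamma_n=O(n^{-2})$. In particular, it is undecidable whether a frustration-free chain is gapped.
\end{theorem}
\begin{proof}
Let $S_M=(\Sigma,R,Z)$, let $\Lambda=(\Sigma\times\{0,1\})\cup\{\bot\}$, and let $D=|\Lambda|$. Call a pair in $\Lambda^2$ \emph{bad} if it contains $\bot$ or its $\Sigma$-components form a forbidden pair. Let $\approx$ be the least equivalence relation on $\Lambda^2$ such that
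\begin{itemize}
\item $(a,s)(b,t)\approx(c,s)(d,t)$ for every rule $ab\leftrightarrow cd$ and all bits $s,t$,
\item $(a,s)(b,t)\approx(a,t)(b,s)$ for all $a,b\in\Sigma$ and all bits $s,t$,
\item any two bad pairs are equivalent.
\end{itemize}
Let $E$ replace a function on $\Lambda^2$ by its average on each class, and put $h=1-E$. This is a rational orthogonal projection. A \emph{move} replaces two adjacent letters of a word by an equivalent pair. The kernel of $H_n$ consists of the functions invariant under moves, so it contains $\Omega_n$.

Suppose $M$ halts, and choose $n_0\ge2$ such that all words in $\Sigma^{n_0}$ are dead. From any word in $\Lambda^{n_0}$, moves lead to a word with a bad pair. That pair can be replaced by $\bot\bot$. Every pair containing $\bot$ is bad, so further moves lead to $\bot^{n_0}$. Hence $\ker H_{n_0}$ is spanned by $\Omega_{n_0}$.

Let $n\ge n_0$. For $1\le j\le n-n_0+1$, let $\Pi_j$ average a function over the letters at sites $j,\dots,j+n_0-1$. The $\Pi_j$ are commuting orthogonal projections whose product is $|\Omega_n\rangle\langle\Omega_n|$. The terms of $H_n$ inside the $j$-th window sum to at least $\gamma_{n_0}(1-\Pi_j)$, and each term lies in at most $n_0$ windows. Therefore
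\[
n_0H_n\ \ge\ \gamma_{n_0}\sum_j(1-\Pi_j)\ \ge\ \gamma_{n_0}\Big(1-\prod_j\Pi_j\Big)\ =\ \gamma_{n_0}\big(1-|\Omega_n\rangle\langle\Omega_n|\big).
\]
This proves (a).

Suppose $M$ does not halt. Let $C\subseteq\Sigma^n$ be a reachability class of alive words. If $ab$ is a factor of a word in $C$, then $ab$ is alive. So the class of $(a,s)(b,t)$ contains no bad pair, and it consists exactly of the pairs $(c,s')(d,t')$ with $ab\reach cd$ and $s't'\in\{st,ts\}$. In particular $C\times\{0,1\}^n$, seen as a subset of $\Lambda^n$, is closed under moves.

Consider the functions that vanish outside this set and depend only on the bits inside it. On these, $h_{j,j+1}$ acts as $\frac12(1-\tau_j)$, where $\tau_j$ exchanges bits $j$ and $j+1$. So $H_n$ maps the function $\sum_j c_js_j$ of the bits $s_1,\dots,s_n$ to $\sum_j(\frac12\Delta c)_js_j$, where $\Delta$ is the Laplacian of the path on $n$ vertices. The vector $c_j=\cos(\pi l(j-\frac12)/n)$ is an eigenvector of $\Delta$ with eigenvalue $2-2\cos(\pi l/n)$. This proves (b).
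\qed\end{proof}

The operator $-H_n$ in this proof generates a classical Markov chain. Each pair of adjacent letters is resampled at rate one, uniformly from its class. The proof therefore also shows that no algorithm decides whether such a chain, for all large $n$, is irreducible with bounded relaxation time.

\section{Quadratic algebras, semigroups and pro-$p$ groups}
A \emph{quadratic algebra} over a field $K$ is a quotient of a finitely generated free associative algebra $K\langle\Sigma\rangle$ by homogeneous relations of degree two. For a system $S=(\Sigma,R,Z)$, let $A(S)$ be the quadratic algebra with relations $ab=cd$ for the rules and $ab=0$ for the forbidden pairs. Its defining ideal is spanned by the illegal words and the differences of words one step apart. So the reachability classes of alive words form a basis of $A(S)$.

\begin{proposition}\label{prop:algebra}
Over any field, no algorithm distinguishes finite-dimensional quadratic algebras from quadratic algebras of exponential growth, even if every relation has the form $ab=cd$ or $ab=0$.
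\end{proposition}
\begin{proof}
The algebra $A(S_M)$ is finite-dimensional if $M$ halts, and nonzero in every degree otherwise. Add to each letter a bit that the rules leave in place and the forbidden pairs ignore. This multiplies the dimension in degree $n$ by $2^n$.
\qed\end{proof}

\begin{proposition}
There is an infinite finitely presented semigroup with zero that satisfies $x^2=0$. Apart from the relations defining the zero, all its relations have the form $ab=cd$ or $ab=0$.
\end{proposition}
\begin{proof}
Take the relations of $A(S_M)$ for a machine $M$ that does not halt. The nonzero elements of the semigroup they define are the classes of nonempty alive words. Now apply Theorem~\ref{thm:mortal}(b).
\qed\end{proof}

We turn to groups. Bridson and Wilton~\cite{bw} showed that triviality of the profinite completion of a finitely presented group is undecidable. For the pro-$p$ completion, triviality can be read off from the abelianization, but we show that finiteness cannot be decided.

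For a ring $B$, the Steinberg group $\St_5(B)$ has generators $x_{ij}(b)$, for $b\in B$ and distinct $i,j\in\{1,\dots,5\}$. Its relations are $x_{ij}(a)x_{ij}(b)=x_{ij}(a+b)$ and
\[
[x_{ij}(a),x_{jl}(b)]=x_{il}(ab)\ \ (i\ne l),\qquad
[x_{ij}(a),x_{kl}(b)]=1\ \ (j\ne k,\ i\ne l).
\]
It is perfect, and it maps to $\GL_5(B)$ by sending the generators to elementary matrices. We use two known facts. If $B$ is a finitely presented ring, then $\St_5(B)$ is finitely presented~\cite{km}. If $B$ is finitely generated as a module over its centre, then the kernel of $\St_5(B)\to\GL_5(B)$ is central~\cite{tulenbaev}.

\begin{proposition}
Fix a prime $p$. From a Turing machine $M$ one can compute a finite presentation of a group that is finite if $M$ halts, and has infinite pro-$p$ completion otherwise. Hence finiteness of finitely presented pro-$p$ groups is undecidable.
\end{proposition}
\begin{proof}
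Let $A=A(S_M)$ over $\mathbb F_p$, with generators $a_1,\dots,a_D$, and let $B$ be the ring of $D\times D$ matrices over $A$. It is generated by three elements: the matrix unit $e_{11}$, a cyclic permutation matrix, and $\mathrm{diag}(a_1,\dots,a_D)$. Rewriting the usual presentation of a matrix ring in these generators, we compute a presentation $B=F/(f_1,\dots,f_s)$, where $F=\mathbb F_p\langle y_1,y_2,y_3\rangle$.

Fix, independently of $M$, a finite presentation of $\St_5(F)$ on the generators $x_{ij}(1)$ and $x_{ij}(y_l)$. The Steinberg relations express any $x_{ij}(f)$ effectively in these generators. Add the relations $x_{ij}(f_l)=1$ for all $i,j,l$. The elements $f$ for which all $x_{ij}(f)$ become trivial form a two-sided ideal, so we obtain a finite presentation of $\St_5(B)$. Let $G$ be the kernel of the map $\St_5(B)\to\GL_{5D}(\mathbb F_p)$ induced by $a_l\mapsto0$. It has finite index, and the Reidemeister--Schreier procedure computes a finite presentation of it.

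If $M$ halts, then $B$ is finite. So $\St_5(B)$ is a perfect group whose centre has finite index. It is finite by Schur's theorem, and so is $G$.

If $M$ does not halt, let $A_{\ge n}$ be the ideal of $A$ spanned by words of length at least $n$. The image of $G$ in $\GL_{5D}(A/A_{\ge n})$ consists of matrices congruent to the identity modulo $A_{\ge1}$, so it is a finite $p$-group. It contains distinct images of $x_{12}(aI)$ for all $a\in A_{\ge1}/A_{\ge n}$, so its order tends to infinity with $n$. Thus the pro-$p$ completion of $G$ is infinite. Finally, a finite presentation of $G$ also presents this completion as a pro-$p$ group.
\qed\end{proof}

\section{Final remarks}
In Theorem~\ref{thm:ff} the local dimension has to be part of the input. For fixed $D$, the matrices $h$ for which $h_{1,2},\dots,h_{n-1,n}$ have a common nonzero null vector form an algebraic set, and these sets decrease with $n$. By Hilbert's basis theorem they stabilize at some $n(D)$. So frustration-freeness is decidable for each fixed $D$, by examining one finite chain. Theorem~\ref{thm:ff} says that $n(D)$ has no computable upper bound.

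This argument does not apply to the gap. The frustrated chains of~\cite{bclp} have a fixed local dimension, with the input encoded in the matrix entries. We do not know whether Theorem~\ref{thm:gap} holds for some fixed $D$.

We have considered only open boundary conditions, and in case (b) of Theorem~\ref{thm:gap} the ground space is degenerate. It would be interesting to know whether the gap remains undecidable for frustration-free chains on a ring that have a unique ground state at every length.

\begin{thebibliography}{99}
\bibitem{anick} Anick, D.J.: Diophantine equations, Hilbert series, and undecidable spaces. Ann. of Math. \textbf{122} (1985) 87--112

\bibitem{bclp} Bausch, J., Cubitt, T.S., Lucia, A., Perez-Garcia, D.: Undecidability of the spectral gap in one dimension. Phys. Rev. X \textbf{10} (2020) 031038

\bibitem{bco} Bausch, J., Cubitt, T.S., Ozols, M.: The complexity of translationally invariant spin chains with low local dimension. Ann. Henri Poincar\'e \textbf{18} (2017) 3449--3513

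\bibitem{bg} Bravyi, S., Gosset, D.: Gapped and gapless phases of frustration-free spin-$\frac12$ chains. J. Math. Phys. \textbf{56} (2015) 061902

\bibitem{bw} Bridson, M.R., Wilton, H.: The triviality problem for profinite completions. Invent. Math. \textbf{202} (2015) 839--874

\bibitem{cpw} Cubitt, T.S., Perez-Garcia, D., Wolf, M.M.: Undecidability of the spectral gap. Nature \textbf{528} (2015) 207--211

\bibitem{drs} Durand, B., Romashchenko, A., Shen, A.: Fixed-point tile sets and their applications. J. Comput. Syst. Sci. \textbf{78} (2012) 731--764

\bibitem{fnw} Fannes, M., Nachtergaele, B., Werner, R.F.: Finitely correlated states on quantum spin chains. Comm. Math. Phys. \textbf{144} (1992) 443--490

\bibitem{gacs} G\'acs, P.: Reliable computation with cellular automata. J. Comput. Syst. Sci. \textbf{32} (1986) 15--78

\bibitem{gm} Gosset, D., Mozgunov, E.: Local gap threshold for frustration-free spin systems. J. Math. Phys. \textbf{57} (2016) 091901

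\bibitem{ipkb} Ivanov-Pogodaev, I., Kanel-Belov, A.: Construction of infinite finitely presented nilsemigroup. arXiv:1412.5221

\bibitem{knabe} Knabe, S.: Energy gaps and elementary excitations for certain VBS-quantum antiferromagnets. J. Stat. Phys. \textbf{52} (1988) 627--638

\bibitem{km} Krsti\'c, S., McCool, J.: Presenting $\GL_n(k\langle T\rangle)$. J. Pure Appl. Algebra \textbf{141} (1999) 175--183

\bibitem{lp} Lewis, H.R., Papadimitriou, C.H.: Symmetric space-bounded computation. Theoret. Comput. Sci. \textbf{19} (1982) 161--187

\bibitem{movassagh} Movassagh, R., Farhi, E., Goldstone, J., Nagaj, D., Osborne, T.J., Shor, P.W.: Unfrustrated qudit chains and their ground states. Phys. Rev. A \textbf{82} (2010) 012318

\bibitem{pp} Polishchuk, A., Positselski, L.: Quadratic Algebras. University Lecture Series 37, AMS (2005)

\bibitem{post} Post, E.L.: Recursive unsolvability of a problem of Thue. J. Symbolic Logic \textbf{12} (1947) 1--11

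\bibitem{scarpa} Scarpa, G., Moln\'ar, A., Ge, Y., Garc\'ia-Ripoll, J.J., Schuch, N., P\'erez-Garc\'ia, D., Iblisdir, S.: Projected entangled pair states: fundamental analytical and numerical limitations. Phys. Rev. Lett. \textbf{125} (2020) 210504

\bibitem{tulenbaev} Tulenbaev, M.S.: Schur multiplier of a group of elementary matrices of finite order. J. Soviet Math. \textbf{17} (1981) 2062--2067

\bibitem{wrochna} Wrochna, M.: Reconfiguration in bounded bandwidth and tree-depth. J. Comput. Syst. Sci. \textbf{93} (2018) 1--10. arXiv:1405.0847
\end{thebibliography}

\end{document}
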